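\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[The isomorphism problem for surfaces over $\Qb$]
{The isomorphism problem for surfaces\\ over the algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether two normal projective surfaces over
$\Qb$ are isomorphic. This holds already for rational surfaces with a single
singular point, and one of the two surfaces can be fixed. The same is true for
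smooth quasi-projective rational surfaces and for smooth projective threefolds.
With the help of conic bundles we construct a smooth rational surface, determine
all its automorphisms, and show that their action on two rational curves encodes
the word problem of any given finitely presented group.
\end{abstract}

\maketitle

\section{Introduction}

In the survey \cite{Poonen} Poonen discusses the following question, which he
attributes to Totaro: is there an algorithm which decides whether two varieties
over $\Qb$, given by equations, are isomorphic? In \cite{Poonen2} he shows that a
related problem is undecidable, namely the existence of an automorphism sending a
given point into a given subvariety. In the positive direction, Yasuda
\cite{Yasuda} gives algorithms in several cases. These include projective schemes
of dimension one, reduced quasi-projective curves, and smooth projective varieties
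with big canonical or anticanonical bundle. So the first dimension to consider is
two.

Here we show that in dimension two the answer is negative. The main result is
Theorem \ref{main}: over $\Qb$ the isomorphism problem is undecidable for normal
projective rational surfaces and for smooth quasi-projective rational surfaces.
By Yasuda's results the dimension is optimal in both cases. We also obtain
undecidability for smooth projective threefolds. We do not settle the case of
surfaces which are at the same time smooth and projective, see section
\ref{final}.

All these varieties come from one smooth projective rational surface $S$. Its
automorphisms preserve two disjoint rational curves $C_1$, $C_2$, and the image of
\[
\Aut(S)\longrightarrow \Aut(C_1)\times\Aut(C_2)\simeq
\mathrm{PGL}_2(\Qb)\times \mathrm{PGL}_2(\Qb)
\]
has undecidable membership problem. The difficulty is to prescribe the action on
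the two curves, using only algebraic numbers, without creating further
automorphisms.

Several ingredients come from earlier work. The group theory is an adaptation of
Mihailova's construction in a product of two free groups \cite{Mihailova}. Cremona
transformations fixing a smooth cubic pointwise were used by Blanc \cite{Blanc}
to produce free products of automorphisms. The restriction of line bundles to an
anticanonical curve is a standard tool (cf.\ \cite{Looijenga}, \cite{McMullen}),
and our reduction of degrees follows the classical method of Noether. Lesieutre
\cite{Lesieutre} used the action on an invariant rational curve, together with
blow-ups, to transfer properties of subgroups of $\mathrm{PGL}_2$ to varieties;
for surfaces see \cite{DO}, \cite{DOYZ}.

The paper is organized as follows. In section \ref{prelim} we describe a family of
conic bundles having $C_1$ and $C_2$ as components of fibers. In section
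\ref{maps} we attach to each of them birational maps with prescribed action on
these curves. In section \ref{cube} we define $S$ and find its automorphisms
(Theorem \ref{aut}). In section \ref{action} we choose the parameters according to
a presentation of a group, and in section \ref{undec} we state and prove the main
theorem.

\section{Preliminary results}\label{prelim}

Varieties and points are defined over $\Qb\subset\C$. The word \emph{open} without
further specification refers to the classical topology on complex points.

We fix a smooth cubic $B\subset\PP^2$ with $j(B)\neq 0,1728$. On a surface
obtained by successively blowing up points of $B$, the strict transform of $B$ is
an anticanonical curve, which we call again $B$. We denote by $L$ the class of a
line, by $E_b$ the exceptional class over a point $b$, and by $\rho$ the
restriction map from the Picard group of the surface to $\Pic(B)$. A class and its
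pull-backs have the same name.

\begin{defi}
The points $b_1,\dots,b_r\in B(\Qb)$ are \emph{independent} if the classes
$\rho(L),b_1,\dots,b_r$ are $\Z$-linearly independent in $\Pic(B)$.
\end{defi}

\begin{lemma}\label{indep}
Given finitely many independent points and a non-empty open subset of $B(\C)^r$,
there is an algebraic point of this subset whose coordinates, together with the
given points, are independent.
\end{lemma}

\begin{proof}
The group $\Pic^0(B)(\Qb)$ has infinite rank \cite{FJ}, so we can add $r$ points
keeping independence. Translating them by torsion points does not affect
independence, and the torsion points are dense.
\end{proof}

\subsection{The surface $Y$}
We fix independent points $z_1,z_2$. For $j=1,2$ we blow up $z_j$ and then the
point where $B$ meets the exceptional curve. Let $Y$ be the resulting surface and
let $Z_j,Z_j'$ be the two total exceptional classes over $z_j$. Then
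\[
C_j=Z_j-Z_j'
\]
is a $(-2)$-curve disjoint from $B$. We identify it with the line of tangent
directions at $z_j$. We put
\[
M=-K_Y=3L-Z_1-Z_1'-Z_2-Z_2'.
\]
This class is nef, $M^2=5$ and $M\cdot C_j=0$.

\subsection{The conic bundles}\label{conic}
Let $z_1,z_2,p,q$ be independent and let $Y_{p,q}$ be the blow-up of $Y$ at $p$
and $q$. For $\{j,l\}=\{1,2\}$ we consider the classes
\[
\begin{array}{c}
F=M-2E_p-E_q,\\[2pt]
A_j=L-Z_j-E_p,\qquad A_j'=2L-Z_j-Z_l-Z_l'-E_p-E_q.
\end{array}
\]

\begin{prop}\label{bundle}
The classes $A_j$, $A_j'$ are classes of $(-1)$-curves. The system $|F|$ defines a
conic bundle on $Y_{p,q}$, and the chains $A_j+C_j+A_j'$, $j=1,2$, are two of its
fibers. Any other singular fiber consists of two $(-1)$-curves.
\end{prop}

\begin{proof}
On $Y_{p,q}$ we have $B^2=3$, so $B$ is nef. By independence $\ker\rho$ is
generated by $C_1,C_2$, hence these are the only curves orthogonal to $B$.

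Let $A$ be one of the four classes. Then $A^2=-1$, $A\cdot B=1$, and $A$ has
non-negative intersection with $C_1$ and $C_2$. By Riemann--Roch $A=A_0+V$, with
$A_0$ irreducible, $A_0\cdot B=1$, and $V\geq 0$ supported on $C_1\cup C_2$. The
Hodge index theorem and adjunction give $A_0^2=-1$. So $(A+A_0)\cdot V=0$, where
both summands are non-negative. It follows that $V^2=(A-A_0)\cdot V=0$, so $V=0$.

One checks that $F=A_j+C_j+A_j'$, that $A_j\cdot C_j=A_j'\cdot C_j=1$ and
$A_j\cdot A_j'=0$, and that $F^2=0$, $F\cdot B=2$. The two chains have no common
component, so they are fibers of a conic bundle. The last assertion holds because
all the components of the remaining fibers meet $B$.
\end{proof}

We put
\[
\alpha_j=A_j\cap C_j,\quad \alpha_j'=A_j'\cap C_j,\qquad
b_j=A_j\cap B,\quad b_j'=A_j'\cap B,
\]
and we call $(\alpha_j,\alpha_j')$ the \emph{axis} of $(p,q)$ on $C_j$. Observe
that $\alpha_j\neq\alpha_j'$ and that $b_1,b_1',b_2,b_2'$ are distinct.

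\begin{lemma}\label{axis}
For $j=1,2$ the axis on $C_j$ is given by a dominant rational map
$B\times B\dashrightarrow C_j\times C_j$.
\end{lemma}

\begin{proof}
The point $\alpha_j$ is the direction of the line $z_jp$, which is a non-constant
function of $p$ alone. For general $p$, the conics through $z_j$ and $p$ which are
tangent to $B$ at $z_l$ form a pencil with a simple base point at $z_j$. So
distinct members have distinct tangents there. The point $\alpha_j'$ is the
tangent direction of the member through $q$, and this member varies with $q$.
\end{proof}

\section{Birational maps fixing the cubic}\label{maps}

We keep the notation of section \ref{conic}. The conic bundle restricts to a
double cover $B\to\PP^1$, whose involution we denote by $b\mapsto\bar b$. Thus
$b+\bar b=\rho(F)$ in $\Pic(B)$ and $\bar b_j=b_j'$. The line bundle $\rho(10F)$
has degree $20$ and is a pull-back from $\PP^1$. So for a non-zero section $h$ of
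it, the ratio $h(\bar b)/h(b)$ is a well defined rational function on $B$.

\begin{prop}\label{section}
Let $I$ be a finite independent set containing $z_1,z_2,p,q$, and let
$\lambda_1,\lambda_2\in\Qb^*$. There is a section $h$ of $\rho(10F)$, not
vanishing at the points $b_j,b_j'$, such that
\[
h(b_j')/h(b_j)=\lambda_j,\qquad j=1,2,
\]
and with distinct zeros $w_1,\dots,w_{20}$ such that $I$ together with
$w_1,\dots,w_{19}$ is independent.
\end{prop}

\begin{proof}
Let $k$ be a number field over which all the data are defined, and let $V$ be the
space of sections with $h(b_j')=\lambda_jh(b_j)$ for $j=1,2$. It contains the
sections vanishing at the four points $b_j,b_j'$. These form the complete system
of a very ample bundle of degree $16$. The values of a section at the four points
can be prescribed arbitrarily, so $V$ has no base points. Hence $V$ maps $B$
birationally onto a curve of degree $20$.

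The monodromy group of the hyperplane sections of an integral projective curve in
characteristic zero is the full symmetric group \cite[Chapter III, \S1]{ACGH}. By
Hilbert's irreducibility theorem there is $h\in V$, defined over $k$ and not
vanishing at the $b_j,b_j'$, which has $20$ distinct zeros on which
$\mathrm{Gal}(\Qb/k)$ induces all permutations.

We claim that no difference $d_{st}=w_s-w_t$, $s\neq t$, is torsion. Otherwise all
of them are, and they generate a finite group $T\neq 0$. Choose a prime $\ell$
with $T/\ell T\neq0$. The $d_{st}$ are conjugate and generate $T/\ell T$, so none
of them vanishes there. Suppose that $a\,d_{12}+a'd_{34}+a''d_{56}=0$ in
$T/\ell T$. Applying the transposition $(1\,7)$ and subtracting we get
$a\,d_{17}=0$, so $a\equiv0$ mod $\ell$. In the same way $a'\equiv a''\equiv 0$.
Thus $T/\ell T$ has dimension at least three. This is impossible, since a finite
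subgroup of an elliptic curve is generated by two elements.

Now suppose that $\sum_{s\leq 19}a_sw_s$ lies in the span of $\rho(L)$ and $I$.
Then it is Galois invariant, and the transposition $(s\ 20)$ gives
$a_sd_{s,20}=0$. So all the $a_s$ vanish.
\end{proof}

We put $W=\{w_1,\dots,w_{20}\}$ and $\overline W=\{\bar w_1,\dots,\bar w_{20}\}$.
Each of these sets has sum $\rho(10F)$ in $\Pic(B)$. By independence the $40$
points are distinct and none of them lies in the span of $\rho(L)$ and $I$. In
particular they lie on smooth fibers, because the points of $B$ on singular fibers
are cut out by $(-1)$-curves of $Y_{p,q}$.

\begin{prop}\label{map}
There is a birational map $g$ of $Y_{p,q}$ which lifts to an isomorphism from the
blow-up at $W$ to the blow-up at $\overline W$, with the following properties:
\begin{enumerate}
\item $g$ is the identity on $B$;
\item $g$ maps $C_j$ to itself, fixes $\alpha_j$ and $\alpha_j'$, and its
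restriction to $C_j$ has multiplier $\lambda_j$ at $\alpha_j$;
\item $g(E_w)=F-E_{\bar w}$ and $g^{-1}(E_{\bar w})=F-E_w$ for $w\in W$.
\end{enumerate}
\end{prop}

\begin{proof}
We contract the four curves $A_j,A_j'$ and one component of each other singular
fiber. We obtain a $\PP^1$-bundle which contains $B$ as a smooth bisection and
$C_1,C_2$ as fibers, and $Y_{p,q}$ is its blow-up at points of $B$. On a general
fiber, meeting $B$ in $b$ and $\bar b$, we define $g$ to be the automorphism which
fixes these two points and has multiplier $h(\bar b)/h(b)$ at $b$.

Near any fiber we can choose coordinates $x$ on the base and $y$ on the fibers
such that $B$ has equation $y^2=\Delta(x)$. After trivializing
$\mathcal O_{\PP^1}(10)$ we have $h=h_0(x)+h_1(x)y$ with $h_0,h_1$ regular, and
\[
g(x,y)=\left(x,\ \frac{h_0y+h_1\Delta}{h_1y+h_0}\right).
\]
The determinant is $h_0^2-h_1^2\Delta=h(b)h(\bar b)$. So $g$ is biregular outside
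the fibers through $W$. As it is the identity on $B$, there it lifts to $Y_{p,q}$.
This gives (1) and (2).

Near the fiber through $w\in W$ we take analytic coordinates in which $B$ is
$\{y=0\}\cup\{y=\infty\}$, $w=(0,0)$ and $\bar w=(0,\infty)$. Then
$g(x,y)=(x,u(x)y/x)$ with $u(0)\neq0$. This is the elementary transformation which
blows up $w$ and contracts the fiber to $\bar w$. The lifting and (3) follow.
\end{proof}

\section{The surface $S$ and its automorphisms}\label{cube}

Let $m\geq2$. We take pairs $(p_i,q_i)$, $i=1,\dots,m$, such that $z_1,z_2$ and
all the $p_i,q_i$ are independent. We also take arbitrary numbers
$\lambda_{i1},\lambda_{i2}\in\Qb^*$. We apply Proposition \ref{section}
successively for $i=1,\dots,m$, adding each time the $19$ new points to $I$. We
obtain classes $F_i$, sets $W_i^0=W_i$ and $W_i^1=\overline{W_i}$, and birational
maps $g_i$.

For $\eps\in\{0,1\}^m$ let $S_\eps$ be the blow-up of $Y$ at all the $p_i$, $q_i$
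and at all the points of the sets $W_i^{\eps_i}$. We put $S=S_{(0,\dots,0)}$. On
$S_\eps$ we define
\[
\nu_i=10F_i-\sum_{w\in W_i^{\eps_i}}E_w,\qquad
N=\langle C_1,C_2,\nu_1,\dots,\nu_m\rangle .
\]

\begin{lemma}\label{kernel}
The lattice $N$ is primitive in $\Pic(S_\eps)$, and $N=\ker\rho$.
\end{lemma}

\begin{proof}
We have $N\subset\ker\rho$. The generators of $N$, together with
$L,Z_1,Z_2,E_{p_i},E_{q_i}$ and $19$ of the $E_w$ for each $i$, form a basis of
$\Pic(S_\eps)$. The latter classes have linearly independent images in $\Pic(B)$.
For $\eps=0$ this holds by construction, and replacing $w$ by
$\bar w=\rho(F_i)-w$ does not affect it.
\end{proof}

Suppose that $\eps_i=0$ and that $\eps'$ differs from $\eps$ only in the $i$-th
entry. Since $g_i$ is the identity on $B$, it fixes the additional points which we
blow up. So it defines an isomorphism $S_\eps\to S_{\eps'}$.

\begin{defi}
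A word in the $g_i^{\pm1}$ is \emph{admissible} if for each $i$ the exponents of
$g_i$, read from right to left, form a sequence $+1,-1,\dots,+1,-1$, possibly
empty.
\end{defi}

Admissible words correspond to closed paths, based at $0$, along the edges of the
cube $\{0,1\}^m$. Hence each of them defines an automorphism of $S$.

\begin{theorem}\label{aut}
Every automorphism of $S$ is given by an admissible word. In particular $\Aut(S)$
is countable and preserves each of the curves $B$, $C_1$, $C_2$.
\end{theorem}

\begin{proof}
Let $\psi\in\Aut(S)$ and $K=K_S$. We divide the argument into four steps.

\smallskip
\textit{Step 1: $\psi$ is the identity on $B$.} We have $K^2=5-22m<-2$. So $B$ is
the only anticanonical curve and $\psi(B)=B$. By the assumption on $j(B)$, the map
$\psi$ acts on $\Pic^0(B)$ as a sign $\delta=\pm1$. By Lemma \ref{kernel} we have
$\psi^*x-\delta x\in N$ for $x\in K^\perp$. Since $\psi^*K=K$, for every
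$x\in\Pic(S)$ we get
\begin{equation}\label{sign}
\psi^*x-\delta x-(1-\delta)\frac{x\cdot K}{K^2}\,K\in N\otimes\Q .
\end{equation}
The class $v=E_{p_1}-2E_{q_1}$ is orthogonal to $N$, and $v\cdot K=1$. If
$\delta=-1$ we take $x=E_{q_2}$ and intersect \eqref{sign} with $v$. This gives
$\psi^*x\cdot v=-2/K^2$, which is not an integer. So $\delta=1$, and $\psi$ acts
on $B$ as a translation. As $N$ is primitive, \eqref{sign} gives
$\rho(\psi^*x)=\rho(x)$ for all $x$. For $x=E_{q_1}$ this says that the
translation fixes $q_1$, so it is trivial.

\smallskip
In the remaining steps $\varphi:S_\eps\to S$ is any isomorphism which is the
identity on $B$. The class $y=\varphi^*M$ is nef, and $y-M\in N$ by Lemma
\ref{kernel}. We write
\[
y=M+\sum_i x_i\nu_i-c_1C_1-c_2C_2,\qquad n_i=10x_i,\qquad d=1+\sum_i n_i .
\]
The coefficients are non-negative integers, because $x_i=y\cdot E_w$ for
$w\in W_i^{\eps_i}$ and $2c_j=y\cdot C_j$. A computation gives
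\begin{equation}\label{degrees}
y\cdot M=5d,\qquad y\cdot\nu_i=50(d-n_i)-2n_i,
\end{equation}
and the equality $y^2=5$ becomes
\begin{equation}\label{square}
5d^2-5=\frac{26}{5}\sum_i n_i^2+2(c_1^2+c_2^2).
\end{equation}
Intersecting $y$ with the effective classes $L-Z_1-Z_2$ and $L-Z_j-E_{p_i}$ we
obtain
\begin{equation}\label{lines}
c_1+c_2\leq d,\qquad c_j\leq 2(d-n_i)\quad\mbox{for all }i,j.
\end{equation}

\smallskip
\textit{Step 2: if $d>1$, then $y\cdot\nu_i<0$ for some $i$.} Note that
$d\geq 11$. Let $n$ be the largest of the $n_i$ and let $t=d-n\geq1$. By
\eqref{degrees} we have to prove that $n>25t$.

If $n<t$, then $\sum n_i^2\leq nd\leq d^2/2$, and $c_1^2+c_2^2\leq d^2$ by
\eqref{lines}. So \eqref{square} gives $5d^2-5\leq\frac{23}{5}d^2$, which is false
for $d\geq11$. Hence $n\geq t$.

The other $n_i$ have sum $t-1$, so $\sum n_i^2\leq n^2+(t-1)^2\leq n^2+t^2-1$. By
\eqref{lines} we have $c_1^2+c_2^2\leq 2td$. Now \eqref{square} gives
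\[
5(n+t)^2<\frac{26}{5}(n^2+t^2)+4t(n+t),
\]
that is $n^2-30nt+21t^2>0$. The polynomial $s^2-30s+21$ is negative at $s=1$ and
at $s=25$, hence on the whole interval $[1,25]$. Therefore $n>25t$.

\smallskip
\textit{Step 3: if $d>1$, one can lower $d$.} Take $i$ as in Step 2. Let
$\gamma:S_\eps\to S_{\eps'}$ be $g_i$ if $\eps_i=0$ and $g_i^{-1}$ if $\eps_i=1$.
Then $\gamma^*M-M\in N$. By Proposition \ref{map}, this class has intersection
$M\cdot(F_i-E_{\bar w})=5$ with $E_w$ for $w\in W_i^{\eps_i}$. It is orthogonal to
the other $E_w$ and to $C_1,C_2$, as these curves are preserved by $\gamma$. So
$\gamma^*M=M+5\nu_i$. The isomorphism $\varphi\gamma^{-1}:S_{\eps'}\to S$ is the
identity on $B$, and
\[
(\varphi\gamma^{-1})^*M\cdot M=y\cdot\gamma^*M=5d+5\,y\cdot\nu_i<5d .
\]

\smallskip
\textit{Step 4: if $d=1$, then $\eps=0$ and $\varphi$ is the identity.} In this
case all $x_i$ vanish, and $c_1=c_2=0$ by \eqref{square}. So $\varphi^*M=M$. As
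before
\[
\varphi^*L=L+\sum x_i'\nu_i-c_1'C_1-c_2'C_2\qquad\mbox{with } x_i'\geq0 .
\]
From $\varphi^*L\cdot M=L\cdot M$ and $\nu_i\cdot M=50$ we get $x_i'=0$. Then
$(\varphi^*L)^2=1$ gives $c_1'=c_2'=0$. Thus $\varphi$ is induced by a projective
transformation of $\PP^2$. This transformation fixes $B$ pointwise, so it is the
identity. Then $S_\eps$ and $S$ are blow-ups of the same points, and $\eps=0$.

\smallskip
We start from $\varphi=\psi$ and apply Step 3 until $d=1$. By Step 4 we obtain
$\psi=\gamma_r\cdots\gamma_1$, where $\gamma_1,\dots,\gamma_r$ is a closed path in
the cube based at $0$.
\end{proof}

\section{The action on the curves $C_1$ and $C_2$}\label{action}

Let $\cF$ be the free group on the symbols $g_1,\dots,g_m$. The elements which are
represented by admissible words form a subgroup $\Gamma\subset\cF$. For $j=1,2$ we
define
\[
r_j:\cF\longrightarrow\Aut(C_j)
\]
by sending $g_i$ to the transformation whose fixed points are given by the axis of
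$(p_i,q_i)$ on $C_j$, with multiplier $\lambda_{ij}$ at the first point. If
$\lambda_{ij}=1$ this means the identity. By Theorem \ref{aut} and Proposition
\ref{map}, the image of $\Aut(S)$ in $\Aut(C_1)\times\Aut(C_2)$ is
\[
G=\{(r_1(\gamma),r_2(\gamma)):\ \gamma\in\Gamma\}.
\]

\subsection{The choice of the parameters}
Let
\[
H=\langle x_1,\dots,x_s\mid R_1,\dots,R_e\rangle
\]
be a finitely presented group, where the $R_l$ are non-empty reduced words. We
take $m=s+2+3e$ and rename the generators of $\cF$ as
\[
a_0,a_1,\dots,a_{s+1},\qquad t_l,u_l,v_l\quad(l=1,\dots,e).
\]
We write $[x,y]=x^{-1}y^{-1}xy$. Let $\Phi$ be the free group on
$x_1,\dots,x_{s+1}$. We define a homomorphism $\Phi\to\cF$,
$\omega\mapsto\widehat\omega$, by
\[
\widehat x_k=[a_k,a_0].
\]
These words are admissible, so the image lies in $\Gamma$.

We need the following observation. Let $\Pi$ be a group with elements
$y_1,\dots,y_{s+1}$. In $\Pi^{\Z}\rtimes\Z$ let $\sigma$ be the generator of $\Z$
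with $\sigma^{-1}(f_n)_n\sigma=(f_{n+1})_n$. Then the assignment
\begin{equation}\label{wreath}
a_0\mapsto\sigma,\qquad a_k\mapsto (y_k^{\,n})_{n\in\Z}
\end{equation}
sends $\widehat x_k$ to the constant sequence $y_k$. For $\Pi=\Phi$ this shows
that $\omega\mapsto\widehat\omega$ is injective.

\begin{prop}\label{parameters}
One can choose the independent points $p_i,q_i$ and the numbers
$\lambda_{ij}\in\Qb^*$ in such a way that:
\begin{enumerate}
\item[(a)] $r_1$ is injective on the subgroup generated by all the $a_k,u_l,v_l$;
\item[(b)] $r_1(t_lu_lv_l)=r_1(\widehat R_l)$ for $l=1,\dots,e$;
\item[(c)] $r_2$ is injective on the subgroup generated by the $a_k$, and it is
trivial on all the $t_l,u_l,v_l$.
\end{enumerate}
\end{prop}

\begin{proof}
By a \emph{Schottky system} we mean a finite set of M\"obius transformations with
two closed discs for each of them, all these discs being disjoint, such that each
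transformation maps the exterior of its first disc onto the interior of its second
disc. Such a system freely generates a free group, whose non-trivial elements are
loxodromic. Given two distinct points outside the discs, we can add to the system
any transformation with these fixed points whose multiplier is large enough in
absolute value.

By Lemmas \ref{indep} and \ref{axis} we choose the pairs $(p,q)$ for the $a_k$ so
that, on each $C_j$, the $2(s+2)$ points of their axes are distinct. With large
multipliers we get Schottky systems on $C_1$ and on $C_2$. For all other
generators we take multiplier $1$ on $C_2$. This gives (c).

Now we treat the relators one after the other, working on $C_1$. The
transformation $R=r_1(\widehat R_l)$ is loxodromic, since $\widehat R_l\neq1$. To
a pair of points of $C_1$ we associate the line in $\mathfrak{sl}_2$ formed by the
vector fields vanishing there. This identifies $\mathrm{Sym}^2C_1$ with
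$\PP(\mathfrak{sl}_2)$. Let $\mathfrak t_R$ be the line given by the fixed points
of $R$. By Lemmas \ref{indep} and \ref{axis} we choose the pairs $(p,q)$ for $u_l$
and $v_l$, keeping independence, so that:
\begin{itemize}
\item the four points of their axes are distinct and lie outside the discs used so
far;
\item the corresponding lines $\mathfrak t_u,\mathfrak t_v$ span $\mathfrak{sl}_2$
together with $\mathfrak t_R$.
\end{itemize}
Let $U_\lambda$, $V_\mu$ be the transformations with these axes and with
multipliers $\lambda,\mu$. We consider the rational map, defined over $\Qb$,
\[
f:(\C^*)^2\dashrightarrow\mathrm{Sym}^2C_1,\qquad
(\lambda,\mu)\mapsto\mbox{the fixed points of }RV_\mu^{-1}U_\lambda^{-1}.
\]
Near $R$, the map sending a transformation to its pair of fixed points is a
submersion, and its fiber through $R$ has tangent space $R\,\mathfrak t_R$. The
differential of $(\lambda,\mu)\mapsto RV_\mu^{-1}U_\lambda^{-1}$ at $(1,1)$ has
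image $R(\mathfrak t_u+\mathfrak t_v)$. So $f$ is \'etale at $(1,1)$, and hence on
a dense Zariski open set.

Let $\Omega$ be the non-empty open set where $f$ is \'etale and where
$|\lambda|,|\mu|$ are so large that $U_\lambda,V_\mu$ can be added to the Schottky
system. Then $f(\Omega)$ is open. By the same two lemmas we choose the pair
$(p,q)$ for $t_l$, keeping independence, so that its axis is $f(\lambda,\mu)$ for
some $(\lambda,\mu)\in\Omega$. The point $(\lambda,\mu)$ is isolated in the fiber
of $f$ over an algebraic point, so it is algebraic. We put
\[
r_1(u_l)=U_\lambda,\qquad r_1(v_l)=V_\mu,\qquad
r_1(t_l)=RV_\mu^{-1}U_\lambda^{-1}.
\]
These transformations have the required axes and algebraic multipliers, and (b)
holds. At the end the images of all the $a_k,u_l,v_l$ form a Schottky system,
which gives (a).
\end{proof}

\subsection{The membership problem}
From now on $S$ is constructed with the parameters of Proposition
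\ref{parameters}. For a word $\omega$ in $x_1,\dots,x_s$ we put
\[
\mu_\omega=r_1\big([\widehat x_{s+1},\widehat\omega]\big)\in\Aut(C_1).
\]

\begin{prop}\label{member}
We have $(\mu_\omega,\mathrm{id})\in G$ if and only if $\omega=1$ in $H$.
\end{prop}

\begin{proof}
Let $\Phi_0$ be the set of $\xi\in\Phi$ with $(r_1(\widehat\xi),\mathrm{id})\in G$.
It is a normal subgroup of $\Phi$, because $\widehat\Phi\subset\Gamma$. For
$\zeta\in\Phi$ we put $\eta=\widehat\zeta\,t_lu_lv_l\,\widehat\zeta^{-1}$. The word
\[
[\widehat x_{s+1},\eta]=\widehat x_{s+1}^{-1}\,\eta^{-1}\,\widehat x_{s+1}\,\eta
\]
is admissible. In fact the letters $a_k$ occur in admissible blocks, and each of
$t_l,u_l,v_l$ occurs exactly twice, on the right with exponent $+1$ and on the
left with exponent $-1$. By (c) this word has trivial image under $r_2$. By (b) it
has the same image under $r_1$ as
$[\widehat x_{s+1},\widehat\zeta\widehat R_l\widehat\zeta^{-1}]$. So in
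$\Phi/\Phi_0$ the element $x_{s+1}$ commutes with all conjugates of the relators.
If $\omega=1$ in $H$, it then commutes with $\omega$, and this means that
$(\mu_\omega,\mathrm{id})\in G$.

For the converse let $\Pi=H*\langle x_{s+1}\rangle$ be the free product of $H$
with an infinite cyclic group. We define $\theta:\cF\to\Pi^{\Z}\rtimes\Z$ by
\eqref{wreath} with $y_k=x_k$, and by $\theta(t_l)=\theta(u_l)=\theta(v_l)=1$. By
(c), $\ker r_2$ is the normal closure of the $t_l,u_l,v_l$. By (a) and (b),
$\ker r_1$ is the normal closure of the elements $t_lu_lv_l\widehat R_l^{-1}$.
Hence $\theta$ is trivial on both kernels.

Now let $\gamma\in\Gamma$ satisfy $r_1(\gamma)=\mu_\omega$ and
$r_2(\gamma)=\mathrm{id}$. Then
$\theta([\widehat x_{s+1},\widehat\omega])=\theta(\gamma)=1$. So $\omega$ commutes
with $x_{s+1}$ in the free product $\Pi$, which forces $\omega=1$ in $H$.
\end{proof}

\section{Surfaces with undecidable isomorphism problem}\label{undec}

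We can now state the main result.

\begin{theorem}\label{main}
Let $\mathcal C$ be one of the following classes of varieties over $\Qb$:
\begin{enumerate}
\item normal projective rational surfaces with exactly one singular point;
\item smooth quasi-projective rational surfaces;
\item smooth projective threefolds.
\end{enumerate}
Then there is a variety $X$ in $\mathcal C$ such that no algorithm decides whether
a given member of $\mathcal C$ is isomorphic to $X$ over $\Qb$. This remains true
for inputs defined over a suitable fixed number field.
\end{theorem}

For the first class we have to contract the curve $B$.

\begin{prop}\label{contract}
There is a birational morphism $S\to S'$ onto a normal projective surface which
contracts $B$ to a point and is an isomorphism elsewhere.
\end{prop}

\begin{proof}
Let $D=\nu_1+\dots+\nu_m$, so that $\rho(D)=0$. We have
\[
D=B+9\sum_{i=1}^m F_i+(M-E_{p_1}-E_{p_2})+\sum_{i=3}^m(M-E_{p_i}).
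\]
The classes in parentheses are nef. Indeed each is the pull-back of the class of
$B$ from a surface where $B^2>0$. Since $D\cdot B=0$, it follows that $D$ is nef,
and $D^2\geq 9D\cdot F_1>0$.

Let $Z\neq B$ be an irreducible curve with $D\cdot Z=0$. Then $B\cdot Z=0$ and
$F_i\cdot Z=0$ for all $i$. So $Z\in N$ by Lemma \ref{kernel}, and the
coefficients $x_i=Z\cdot E_w$ of the $\nu_i$ in $Z$ are non-negative. From
$F_i\cdot Z=50\sum_{k\neq i}x_k=0$ we see that they all vanish. Hence $Z$ is $C_1$
or $C_2$.

The divisor $-(B+C_1+C_2)$ has positive degree on the three curves orthogonal to
the nef and big divisor $D$. So by Kodaira's lemma and Nakai's criterion
$A=aD-B-C_1-C_2$ is ample for $a\gg0$. The divisor $D'=A+B$ is nef and big, and
$\rho(D')=0$. By Kawamata--Viehweg vanishing $H^1(D'-B)=H^1(K_S+D')=0$, so $D'$
has a section vanishing nowhere on $B$. If $bA$ is very ample, then $|bD'|$ has no
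base points, embeds $S\setminus B$ and contracts $B$. We take the Stein
factorization of this morphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the theorem of Novikov and Boone \cite{Novikov}, \cite{Boone} there is a
finitely presented group $H$ for which no algorithm decides whether a word is
trivial. Let $S$ be the surface constructed from $H$ in section \ref{action}. On
each $C_j$ we fix a set $P_j$ of five algebraic points with trivial stabilizer in
$\Aut(C_j)$. For a word $\omega$ we put
\[
P=P_1\cup P_2,\qquad P_\omega=\mu_\omega(P_1)\cup P_2 .
\]
By Theorem \ref{aut}, an automorphism of $S$ maps $P$ to $P_\omega$ exactly when
its image in $G$ is $(\mu_\omega,\mathrm{id})$. So Proposition \ref{member} gives
\begin{equation}\label{orbit}
\psi(P)=P_\omega\ \mbox{ for some }\psi\in\Aut(S)
\quad\Longleftrightarrow\quad\omega=1\mbox{ in }H .
\end{equation}
In each of the three cases we define a variety $X_\omega$ from $P_\omega$, and $X$
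in the same way from $P$. An automorphism $\psi$ as in \eqref{orbit} will clearly
induce an isomorphism $X\simeq X_\omega$, and we prove the converse.

(1) Let $X_\omega$ be the blow-up of $S'$ at the ten smooth points $P_\omega$. Its
only singular point is the image of $B$, and its minimal resolution
$\widetilde X_\omega$ is the blow-up of $S$ at $P_\omega$. An isomorphism
$X\to X_\omega$ lifts to the minimal resolutions and maps $B$ to $B$. On
$\widetilde X_\omega$ the only member of $|K_{\widetilde X_\omega}+B|$ is the sum
of the ten exceptional curves over $P_\omega$. So the isomorphism respects these
curves, and it descends to an automorphism of $S$ mapping $P$ to $P_\omega$.

(2) Let $X_\omega=S\setminus P_\omega$. An isomorphism $X\to X_\omega$ is a
birational map of the smooth projective surface $S$ such that neither it nor its
inverse contracts a curve. Hence it is an automorphism of $S$, and it maps $P$ to
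$P_\omega$.

(3) We fix a smooth projective curve $T$ of genus three without non-trivial
automorphisms, and a point $o\in T$. Let $X_\omega$ be the blow-up of $S\times T$
at $P_\omega\times\{o\}$. Since $S$ is rational, an isomorphism $X\to X_\omega$
commutes with the projections to $T$. Over $T\setminus\{o\}$ it is a family of
automorphisms of $S$. As $\Aut(S)$ is countable, this family is constant, say
equal to $\psi$. Then $\psi\times\mathrm{id}$ lifts to an isomorphism of the two
blow-ups, so $\psi(P)=P_\omega$.

Thus in all cases $X_\omega\simeq X$ if and only if $\omega=1$ in $H$.

It remains to see that $X_\omega$ can be computed from $\omega$. We fix projective
models of $S$, $S'$ and $T$, parametrizations of $C_1,C_2$ in these models, the
points of $P$, the point $o$ and the matrices of the $r_1(a_k)$. These are
finitely many data, defined over one number field and independent of $\omega$. The
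coordinates of $P_\omega$ are found by multiplying matrices. Equations for the
blow-ups are then found by elimination. So an algorithm for the isomorphism with
$X$ would solve the word problem of $H$.
\end{proof}

\section{Final remarks}\label{final}

1. We do not know whether the isomorphism problem over $\Qb$ is decidable for
smooth projective surfaces. The resolutions $\widetilde X_\omega$ are natural
candidates for a negative answer. However $B$ is not anticanonical on them, and we
cannot exclude isomorphisms $\widetilde X\to\widetilde X_\omega$ which do not
preserve $B$. Our proof shows that the problem is undecidable for pairs consisting
of a smooth projective rational surface and a smooth elliptic curve on it.

2. The use of two curves is essential for our argument. By Proposition
\ref{parameters} each projection of $G$ is a finitely generated subgroup of a
Schottky group. The group $H$ appears only in the relation between the two actions.

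\begin{thebibliography}{99}

\bibitem{ACGH} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris,
\emph{Geometry of algebraic curves, I}, Springer, 1985.

\bibitem{Blanc} J. Blanc, \emph{On the inertia group of elliptic curves in the
Cremona group of the plane}, Michigan Math. J. 56 (2008).

\bibitem{Boone} W. W. Boone, \emph{The word problem}, Ann. of Math. 70 (1959).

\bibitem{DO} T.-C. Dinh, K. Oguiso, \emph{A surface with discrete and nonfinitely
generated automorphism group}, Duke Math. J. 168 (2019).

\bibitem{DOYZ} T.-C. Dinh, K. Oguiso, X. Yu, Q. Zhou, \emph{A rational surface
with discrete and non-finitely generated automorphism group}, arXiv:2609.40045.

\bibitem{FJ} G. Frey, M. Jarden, \emph{Approximation theory and the rank of
abelian varieties over large algebraic fields}, Proc. London Math. Soc. 28 (1974).

\bibitem{Lesieutre} J. Lesieutre, \emph{A projective variety with discrete,
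non-finitely generated automorphism group}, Invent. Math. 212 (2018).

\bibitem{Looijenga} E. Looijenga, \emph{Rational surfaces with an anticanonical
cycle}, Ann. of Math. 114 (1981).

\bibitem{McMullen} C. T. McMullen, \emph{Dynamics on blowups of the projective
plane}, Publ. Math. IH\'ES 105 (2007).

\bibitem{Mihailova} K. A. Mihailova, \emph{The occurrence problem for direct
products of groups}, Dokl. Akad. Nauk SSSR 119 (1958).

\bibitem{Novikov} P. S. Novikov, \emph{On the algorithmic unsolvability of the
word problem in group theory}, Trudy Mat. Inst. Steklov 44 (1955).

\bibitem{Poonen2} B. Poonen, \emph{Automorphisms mapping a point into a
subvariety}, with an appendix by M. Aschenbrenner, J. Algebraic Geom. 20 (2011).

\bibitem{Poonen} B. Poonen, \emph{Undecidable problems: a sampler}, in:
Interpreting G\"odel, Cambridge Univ. Press, 2014.

\bibitem{Yasuda} T. Yasuda, \emph{The isomorphism problem of projective schemes
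and related algorithmic problems}, Internat. J. Algebra Comput. 33 (2023).

\end{thebibliography}

\end{document}
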